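\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\title{Unramified cohomology of deformations of rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\newtheorem*{question}{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\renewcommand{\AA}{\mathbf A}
\newcommand{\nr}{\mathrm{nr}}
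\newcommand{\ii}{\mathrm i}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\begin{abstract}
We show that a smooth projective rational variety can deform to a variety with non-zero unramified cohomology in any prescribed degree $n\geq 3$. In particular, it can deform to a variety violating the integral Hodge conjecture in codimension $2$. The examples are explicit quadric bundles attached to pairs of elliptic curves, and they are rational exactly when the two curves are related by an isogeny of a prescribed type. We also construct a family of unirational fourfolds in which the integral Hodge conjecture in codimension $2$ fails on the very general fibre and holds on a dense set of fibres. This cannot happen in smaller dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our purpose is to decide whether unramified cohomology can distinguish a rational variety from its deformations. Consider a smooth projective family of complex varieties over a connected base, and suppose that one fibre is rational. Every fibre $X$ is then rationally connected, so that
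\[
H^1_\nr(X,\ZZ/2)=0,\qquad H^2_\nr(X,\ZZ/2)\simeq H^3(X(\CC),\ZZ)[2].
\]
The second group is the invariant of Artin and Mumford \cite{AM}. It is topological, and therefore vanishes on every fibre of the family.

\medskip
In higher degrees there is no such description. Colliot-Th\'el\`ene and Ojanguren \cite{CTO} introduced the groups $H^n_\nr$ as obstructions to rationality and found unirational sixfolds with $H^3_\nr\neq0$. Schreieder \cite{Sch2} later found unirational fourfolds with this property. For rationally connected $X$, Colliot-Th\'el\`ene and Voisin \cite{CTV} constructed an isomorphism
\[
H^3_\nr(X,\QQ/\ZZ)\simeq Z^4(X),
\]
where $Z^4(X)$ is the group of integral Hodge classes of degree $4$ modulo algebraic classes. They point out in their introduction that the behaviour of these groups in families is poorly understood.

\medskip
Outside the rationally connected case, variation is known to occur. The integral Hodge conjecture fails for Koll\'ar's very general hypersurfaces in $\PP^4$ \cite{Kol}, but it holds for the hypersurfaces containing a line. Related phenomena were found by Gabber for products of elliptic curves \cite[Appendix]{CT02}, and by Benoist and Ottem for products of an Enriques surface and a curve \cite{BO}.

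On the other side, Hassett, Pirutka and Tschinkel \cite{HPT} constructed families of fourfolds with a dense set of rational fibres and a stably irrational very general fibre. Schreieder \cite{Sch1} extended this to quadric bundles of higher dimension. These proofs use the degeneration method \cite{Voi15,CTP}. The unramified class lives on a singular limit of the family, and the method neither produces a class on the smooth fibres nor says exactly which of them are rational. We have found no answer in the literature to the following question.

\begin{question}
Can a deformation of a smooth projective rational variety have non-zero unramified cohomology in positive degree? In particular, can it violate the integral Hodge conjecture in codimension $2$?
\end{question}

We answer both parts affirmatively. Let $f$ and $g$ be separable cubic polynomials vanishing at $0$, and consider the elliptic curves
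\[
E: y^2=f(x),\qquad E': y^2=g(x),
\]
with their $2$-torsion points $P=(0,0)$ and $P'=(0,0)$. We call $f$ and $g$ \emph{linked} if there is an isogeny $\psi:E'\to E$ with $\psi(P')=0$ and $\psi(E'[2])=\{0,P\}$.

\begin{thmi}[see Theorem \ref{thm:explicit}]\label{thmi:criterion}
Over an algebraically closed field of characteristic different from $2$, let $X\subset\AA^7$ be the unirational sixfold
\[
z_0^2-x_1z_1^2-x_2z_2^2+x_1x_2z_3^2=t^4-f(x_1)^2g(x_2)^2 .
\]
If $f$ and $g$ are linked, then $X$ is rational. Otherwise $H^3_\nr(X,\ZZ/2)\neq0$, and $X$ is not even retract rational.
\end{thmi}

No genericity assumption appears here. For example, take $f=x^3-x$ and $g=x^3+3x^2+3x$. Then $X$ is irrational over $\CC$, and for $p\geq5$ it is rational over $\overline{\FF}_p$ if and only if $p\equiv 11 \pmod{12}$ (Proposition \ref{prop:reduction}). Letting $f$ and $g$ vary, and iterating the construction, we answer the question in every degree not excluded above.

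\begin{thmi}[see Theorem \ref{thm:families}]\label{thmi:families}
For every $n\geq3$ there is a smooth projective family $\mathcal X\to B$ of unirational complex varieties of dimension $2^n-2$ over a smooth connected surface, and a dense countable union of curves $\Lambda\subset B$, such that:
\begin{itemize}
\item[i)] for $b\in\Lambda$, the fibre $\mathcal X_b$ is rational;
\item[ii)] for $b\notin\Lambda$, one has $H^n_\nr(\mathcal X_b,\ZZ/2)\neq0$.
\end{itemize}
When $n=3$, a fibre is rational if and only if it satisfies the integral Hodge conjecture in codimension $2$.
\end{thmi}

Voisin \cite{Voi06} proved that $Z^4$ vanishes for uniruled threefolds. If one asks only that $Z^4$ vanish on the special fibres, the first possible dimension is therefore $4$. It is attained by a linear section of the sixfold above.

\begin{thmi}[see Theorem \ref{thm:fourfolds}]\label{thmi:fourfolds}
There is a smooth projective family of unirational fourfolds $\mathcal Y_\mu$, parametrized by a non-empty Zariski open subset of $\CC$, such that:
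\begin{itemize}
\item[i)] $Z^4(\mathcal Y_\mu)\simeq(\ZZ/2)^2$ whenever $\mu$ is transcendental;
\item[ii)] $Z^4(\mathcal Y_\mu)=0$ for a dense set of values of $\mu$.
\end{itemize}
\end{thmi}

We do not know whether any of these fourfolds is rational. Thus, for $n=3$, we leave open whether the dimension $6$ in Theorem \ref{thmi:families} can be lowered to $4$ or $5$.

\medskip
Our sixfolds are of the type introduced in \cite{CTO}: a quadric identifies two symbols that never ramify at the same valuation. The additional point is to choose symbols whose residues are unramified Brauer classes on a K3 surface, since such a class can vanish without any degeneration of the surface. We use Kummer surfaces, whose Brauer groups were described by Skorobogatov and Zarhin \cite{SZ}. The same Brauer class was used by Auel and Suresh \cite{AS} to disprove a local-global principle for quadratic forms. The vanishing of a Brauer class is also the source of the rational fibres in \cite{HPT}, and of the rational reductions studied by Frei, Hassett and V\'arilly-Alvarado \cite{FHV}. For the fourfolds, the passage to a conic bundle follows \cite{Sch2}, and the non-vanishing argument is Gabber's.

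\medskip
Section \ref{sec:quadrics} attaches quadric bundles to a Brauer class on a double plane and proves a rationality criterion for them. Section \ref{sec:kummer} specializes to Kummer surfaces and expresses the criterion in terms of isogenies. Section \ref{sec:conics} computes the third unramified cohomology of the fourfolds. Section \ref{sec:applications} contains the applications to families and to reduction modulo primes.

\section*{Notations and conventions}

\noindent\textbf{Geometry}.
We fix an algebraically closed field $k$ of characteristic different from $2$, and a square root $\ii$ of $-1$ in $k$. Varieties are integral. A \emph{valuation} of an extension of $k$ is a discrete valuation of rank one, trivial on $k$. Density of a set of complex points refers to the classical topology.

\medskip
\noindent\textbf{Galois cohomology}.
For a field $M\supset k$ we write $H^n(M)=H^n(M,\ZZ/2)$. The class of $a\in M^\times$ in $H^1(M)$ is denoted by $(a)$, and a cup product of such classes by $(a_1,\dots,a_n)$. One has $(a,1-a)=0$, and also $(a,a)=0$ because $-1$ is a square. Applying the first relation to $a/(a-b)$ gives
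\begin{equation}\tag{S}\label{eq:steinberg}
(a,b)=(a-b,ab)\qquad(a\neq b).
\end{equation}
We write $\pf{a_1,\dots,a_n}$ for the Pfister form $\bigotimes_j\langle1,-a_j\rangle$.

A valuation $v$ of $M$ with residue field $\kappa$ has a residue map $\partial_v:H^n(M)\to H^{n-1}(\kappa)$. It factors through the completion of $M$, and under an extension of valued fields it is multiplied by the ramification index. A class $\theta$ with $\partial_v\theta=0$ is \emph{unramified at $v$}, and then has a specialization $\bar\theta\in H^n(\kappa)$. One has
\begin{align*}
\partial_v\big(\theta\cup(u)\big)&=\partial_v\theta\cup(\bar u)&&\text{if $u$ is a unit},\\
\partial_v\big(\theta\cup(a)\big)&=v(a)\,\bar\theta&&\text{if $\theta$ is unramified at $v$}.
\end{align*}
The classes unramified at every valuation form the group $H^n_\nr(M)$, which is functorial for field extensions. For a variety $X$ we put $H^n_\nr(X)=H^n_\nr(k(X))$; see \cite{CTO,CT95}. We will use the following results.
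\begin{enumerate}
\item[(H1)] The cohomological dimension of $M$ is at most its transcendence degree over $k$.
\item[(H2)] If $X$ is retract rational, for instance stably rational, then $H^n_\nr(X)=0$ for $n>0$ \cite{CTO}, \cite[Prop.~2.15]{Mer}.
\item[(H3)] Let $n\geq2$, and let $M'$ be the function field over $M$ of the affine quadric $\pf{a_1,\dots,a_{n-1}}(z)=a_n$. Then the kernel of $H^n(M)\to H^n(M')$ is generated by $(a_1,\dots,a_n)$. For $n=2$ this is Witt's theorem, which applies to the whole Brauer group. For $n=3$ it is \cite[Satz~5.6]{Ara}. For $n\geq4$ we use it only in characteristic $0$, where it follows from \cite[Th.~2.1]{OVV} and \cite{Voe}.
\end{enumerate}

\noindent\textbf{Hodge classes}.
When $k=\CC$ we also use the coefficients $\QQ/\ZZ$, with all Tate twists trivialized. The map $H^3(M)\to H^3(M,\QQ/\ZZ)$ is injective by \cite{MS}, and we treat it as an inclusion.
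\begin{enumerate}
\item[(H4)] If $X$ is a smooth projective rationally connected complex variety, then $H^3_\nr(X,\QQ/\ZZ)\simeq Z^4(X)$ \cite[Th.~1.1]{CTV}.
\end{enumerate}

\section{Quadric bundles attached to a double plane}\label{sec:quadrics}

In this section we turn the vanishing of a Brauer class on a surface into the rationality of a variety of larger dimension. Section \ref{subsec:symbols} introduces two symbols and shows that they become unramified once they are identified. Section \ref{subsec:criterion} identifies them generically and deduces the criterion, Theorem \ref{thm:criterion}.

\subsection{Two symbols of degree three}\label{subsec:symbols}

\begin{num}\label{num:setup}
Let $F=k(x_1,x_2)$, let $D\in F^\times$ be a non-square, and put $L=F(\sqrt D)$. Let $a,b\in F^\times$ and $\beta=(a,b)\in H^2(F)$. Throughout this section we assume that
\[
\beta_L\in H^2_\nr(L).
\]
Over $K=F(t)$ we put
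\[
c_+=t^2-D,\qquad c_-=t^2+D,\qquad \alpha_\pm=\beta\cup(c_\pm)\in H^3(K).
\]
The polynomials $c_+$ and $c_-$ are irreducible over $F$, and both have residue field isomorphic to $L$.
\end{num}

\begin{lm}\label{lm:dichotomy}
If $\beta_L\neq0$, then $\alpha_+$ and $\alpha_-$ are both non-zero. If $\beta_L=0$, then both are zero, and $c_+$ and $c_+c_-$ are values of the form $\pf{a,b}$ over $K$.
\end{lm}

\begin{proof}
The residue of $\alpha_\pm$ at $c_\pm=0$ is $\beta_L$, which proves the first assertion.

Suppose that $\beta_L=0$. The elements $c_+$ and $c_-$ are the norms from $L(t)$ of $t-\sqrt D$ and $t-\ii\sqrt D$, so $\alpha_\pm=0$ by the projection formula. Moreover, $L$ splits the quaternion algebra of $\beta$, and hence embeds in it. Every norm from $L(t)$ is therefore a reduced norm, that is, a value of $\pf{a,b}$.
\end{proof}

\begin{prop}\label{prop:unramified}
Let $M$ be an extension of $K$ over which $\alpha_+=\alpha_-$. Then this common class $\alpha$ belongs to $H^3_\nr(M)$.
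\end{prop}

\begin{proof}
Let $v$ be a valuation of $M$ with residue field $\kappa$, and put $e=D/t^2$.

If $v(e)>0$, then $c_+=t^2(1-e)$ is a square in the completion, so $\alpha$ vanishes there.

If $v(e)<0$, then $(c_+)=(D)$ over the completion. There $\alpha$ is the image of $\beta\cup(D)\in H^3(F)$, and this group is zero by (H1).

Suppose finally that $v(e)=0$. Choose $\epsilon=\pm1$ so that $1-\epsilon e$ is a unit. Since $\alpha_+=\alpha_-$, we may write $\alpha=\beta\cup(1-\epsilon e)$, whence
\[
\partial_v\alpha=\partial_v\beta\cup(1-\epsilon\bar e).
\]
The field $M(\sqrt e)$ contains $L$, so $\beta$ becomes unramified over it. The valuation $v$ extends to this field with ramification index $1$ and residue field $\kappa(\sqrt{\bar e})$. Thus $\partial_v\beta$ vanishes over $\kappa(\sqrt{\bar e})$, and so equals either $0$ or $(\bar e)=(\epsilon\bar e)$. In both cases $\partial_v\alpha=0$, because $(\epsilon\bar e,1-\epsilon\bar e)=0$.
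\end{proof}

\subsection{The rationality criterion}\label{subsec:criterion}

\begin{num}\label{num:tower}
For $n\geq3$ we define a field $K_n$, an $n$-fold Pfister form $q_n$ over $K_n$, and its symbol $\omega_n\in H^n(K_n)$. Let $K_3$ be the function field over $K$ of the quadric
\[
\pf{a,b}(z)=t^4-D^2,
\]
and put $q_3=\pf{a,b,c_+}$ and $\omega_3=\alpha_+$. Given $K_n$, choose a new variable $s_n$ and let $K_{n+1}$ be the function field over $K_n(s_n)$ of the quadric
\[
q_n(z)=s_n^4-1.
\]
Put $q_{n+1}=q_n\otimes\pf{s_n^2-1}$ and $\omega_{n+1}=\omega_n\cup(s_n^2-1)$.

The field $K_3$ has transcendence degree $6$ over $k$, and the passage from $K_n$ to $K_{n+1}$ adds $2^n$. Hence $K_n$ has transcendence degree $2^n-2$.
\end{num}

\begin{thm}\label{thm:criterion}
Keep the assumptions of Paragraph \ref{num:setup}. Let $n\geq3$, and if $n\geq4$ assume that $k$ has characteristic $0$. The following conditions are equivalent:
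\begin{enumerate}
\item[(i)] $K_n$ is purely transcendental over $k$;
\item[(ii)] $K_n$ is retract rational over $k$;
\item[(iii)] $H^n_\nr(K_n)=0$;
\item[(iv)] $\beta_L=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii) by (H2).

Assume (iv). By Lemma \ref{lm:dichotomy}, the smooth quadric defining $K_3$ has a $K$-point, so $K_3$ is purely transcendental over $K=k(x_1,x_2,t)$. The same lemma shows that $q_3$ is isotropic. Every $q_m$ contains $q_3$, so each subsequent quadric is rational over its field of definition. This proves (i).

Now assume that $\beta_L\neq0$. We show by induction that $\omega_n$ is a non-zero element of $H^n_\nr(K_n)$. By (H3), the kernel of $H^3(K)\to H^3(K_3)$ is $\{0,\alpha_++\alpha_-\}$. Thus $\omega_3$ is unramified by Proposition \ref{prop:unramified}. It is non-zero because neither $\alpha_+$ nor $\alpha_-$ vanishes over $K$.

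For the induction step, write $s=s_n$. Over $K_n(s)$, the classes $\omega_n\cup(s^2-1)$ and $\omega_n\cup(s^2+1)$ are non-zero, since they have residue $\omega_n$ at $s=1$ and $s=\ii$ respectively. By (H3), their sum generates the kernel of restriction to $K_{n+1}$. They therefore have the same non-zero image $\omega_{n+1}$.

Let $v$ be a valuation of $K_{n+1}$. If $v(s)<0$, both elements $s^2\pm1$ have even valuation. If $v(s)\geq0$, one of them is a unit. As $\omega_n$ is unramified, we get $\partial_v\omega_{n+1}=0$ in either case.
\end{proof}

\section{Kummer surfaces and isogenies}\label{sec:kummer}

We now choose the double plane and its Brauer class. Section \ref{subsec:brauer} decides when the class vanishes and proves Theorem \ref{thmi:criterion}. Section \ref{subsec:density} describes the vanishing locus in the Legendre family.

\subsection{The Brauer class}\label{subsec:brauer}

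\begin{num}\label{num:kummer}
Let $f,g\in k[x]$ be separable cubics with $f(0)=g(0)=0$. Define $(E,P)$ and $(E',P')$ as in the introduction, with the points at infinity $O$ as origins. Put
\[
D=f(x_1)g(x_2),\qquad \beta=(x_1,x_2).
\]
Then $L=F(\sqrt D)$ is the function field of the Kummer surface $(E\times E')/\pm1$.

Over $L$ we have $(f(x_1))=(g(x_2))$, while $H^2(k(x_1))=H^2(k(x_2))=0$ by (H1). Consequently
\begin{equation}\tag{T}\label{eq:tsen}
(f(x_1),h)_L=(g(x_2),h)_L=0\qquad\text{for all } h\in k(x_1)^\times\cup k(x_2)^\times .
\end{equation}
\end{num}

\begin{df}
An isogeny $\psi:E'\to E$ \emph{links} $f$ and $g$ if $\psi(P')=0$ and $\psi(E'[2])=\{0,P\}$.
\end{df}

In characteristic $0$, the next result is essentially contained in \cite{SZ}. We give a direct proof valid in every characteristic different from $2$.

\begin{prop}\label{prop:kummer}
The class $\beta_L$ is unramified. It vanishes if and only if $f$ and $g$ are linked.
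\end{prop}

\begin{proof}
Let $v$ be a valuation of $L$. If $v(x_1)\neq0$, then $f(x_1)/x_1$ is a square in the completion: according to the sign of $v(x_1)$, either $f(x_1)/x_1$ or $f(x_1)/x_1^3$ reduces to a non-zero constant. The same holds for $x_2$ and $g$. Up to symmetry there are three cases.
\begin{itemize}
\item If $v(x_1)=v(x_2)=0$, then $\partial_v\beta=0$.
\item If both valuations are non-zero, then $(x_1x_2)=(D)=0$ over the completion. There $\beta=(x_1,x_1)=0$.
\item If $v(x_1)\neq0=v(x_2)$, then $\partial_v\beta=v(x_1)(\bar x_2)$. When $v(x_1)$ is odd, so are $v(f(x_1))$ and $v(g(x_2))$. Then $\bar x_2$ is a non-zero root of $g$, hence a square.
\end{itemize}
So $\beta_L$ is unramified.

Suppose that $\psi$ links $f$ and $g$. Let $\phi:E\to E'$ be the dual isogeny, so that $\phi^*:\Pic^0(E')\to\Pic^0(E)$ is $\psi$. The function $x\circ\phi$ on $E$ is even, hence is an element $\xi\in k(x_1)$. The function $y\circ\phi$ is odd, so $g(\xi)/f(x_1)$ is a square in $k(x_1)$.

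Let $e_0=0,e_1,e_2$ be the roots of $g$. On $E$ we have
\[
\dv(\xi-e_j)=2\phi^*\big([(e_j,0)]-[O]\big),\qquad \dv(x_1)=2\big([P]-[O]\big).
\]
The assumption on $\psi$ therefore says that
\[
\xi,\qquad (\xi-e_1)/x_1,\qquad(\xi-e_2)/x_1
\]
are squares in $k(E)$. In $k(x_1)$, each of them is a square or $f(x_1)$ times a square. Summing \eqref{eq:steinberg} over the three roots gives
\[
\sum_{j=0}^2(x_2-e_j,\xi-e_j)=\big(x_2-\xi,\,g(x_2)g(\xi)\big)=(x_2-\xi,D)
\]
in $H^2(F)$. Over $L$ the right side vanishes. By \eqref{eq:tsen}, the left side becomes
\[
\big((x_2-e_1)(x_2-e_2),x_1\big)_L=\big(x_2g(x_2),x_1\big)_L=\beta_L .
\]
Hence $\beta_L=0$.

Conversely, suppose that $\beta_L=0$. Let $\eta\in H^1_{\text{\'et}}(E,\ZZ/2)$ and $\eta'\in H^1_{\text{\'et}}(E',\ZZ/2)$ correspond to $P$ and $P'$. At the generic points they are the classes $(x_1)$ and $(x_2)$. Since $L\subset k(E\times E')$, the class $\eta\times\eta'$ vanishes at the generic point of $E\times E'$. The Brauer group of a smooth variety injects into that of its function field, so the Kummer sequence shows that $\eta\times\eta'$ is the Chern class of a line bundle.

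Up to pullbacks from the two factors, this line bundle is the pullback of the Poincar\'e bundle under $1\times\psi$, for some homomorphism $\psi:E'\to E$. The K\"unneth component of its Chern class in
\[
H^1_{\text{\'et}}(E,\ZZ/2)\otimes H^1_{\text{\'et}}(E',\ZZ/2)=\Hom(E'[2],E[2])
\]
is the restriction of $\psi$. On the other hand, $\eta\otimes\eta'$ is the map $R\mapsto\langle R,P'\rangle P$, where the bracket is the Weil pairing with values in $\ZZ/2$. This map has kernel $\{0,P'\}$ and image $\{0,P\}$. So $\psi$ is non-zero and links $f$ and $g$.
\end{proof}

\begin{thm}\label{thm:explicit}
Form the fields $K_n$ of Paragraph \ref{num:tower} with $a=x_1$, $b=x_2$ and $D=f(x_1)g(x_2)$. If $n\geq4$, assume that $k$ has characteristic $0$. Then $K_n$ is unirational over $k$. If $f$ and $g$ are linked, it is purely transcendental. Otherwise $H^n_\nr(K_n)\neq0$, and $K_n$ is not retract rational.
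\end{thm}

\begin{proof}
The field $K(\sqrt{x_1})$ is purely transcendental over $k$, and all the Pfister forms in Paragraph \ref{num:tower} become isotropic when $\sqrt{x_1}$ is adjoined. Hence $K_n(\sqrt{x_1})$ is purely transcendental over $k$. The other assertions follow from Theorem \ref{thm:criterion} and Proposition \ref{prop:kummer}.
\end{proof}

\subsection{The Legendre family}\label{subsec:density}

\begin{num}\label{num:legendre}
Let $k=\CC$. For $\lambda\neq0,1$, put $f_\lambda=x(x-1)(x-\lambda)$ and let $E_\lambda$ be the corresponding elliptic curve. We say that $(\lambda,\mu)$ is linked if $f_\lambda$ and $f_\mu$ are linked.

Let $\ell$ be the modular function on the upper half-plane $\mathfrak H$ for which there are isomorphisms
\[
\CC/(\ZZ+\ZZ\tau)\simeq E_{\ell(\tau)},\qquad \tfrac12\mapsto(0,0),\quad\tfrac\tau2\mapsto(1,0).
\]
It is a holomorphic surjection onto $\CC\setminus\{0,1\}$.
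\end{num}

\begin{lm}\label{lm:density}
\begin{enumerate}
\item The linked pairs form a dense countable union of algebraic curves in $(\CC\setminus\{0,1\})^2$.
\item Put $\lambda_0=\ell(\ii/2)$. For a dense set of $\mu$ there are isogenies $\psi_0,\psi_1:E_\mu\to E_{\lambda_0}$ such that
\[
\psi_0(0,0)=\psi_1(1,0)=0,\qquad \psi_0(E_\mu[2])=\psi_1(E_\mu[2])=\{0,(0,0)\}.
\]
\end{enumerate}
\end{lm}

\begin{proof}
(1) Write $\lambda=\ell(\sigma)$ and $\mu=\ell(\tau)$. An isogeny $E_\mu\to E_\lambda$ is multiplication by a non-zero number $\nu=m_1+m_2\sigma$ satisfying $\nu\tau=m_3+m_4\sigma$, with $m_j\in\ZZ$. It links $f_\lambda$ and $f_\mu$ exactly when $m_3$ is odd and $m_1,m_2,m_4$ are even.

The linked pairs are thus the images under $\ell\times\ell$ of countably many graphs
\[
\tau=\frac{m_3+m_4\sigma}{m_1+m_2\sigma},\qquad m_1m_4-m_2m_3>0.
\]
Each image is a modular curve. For fixed $\sigma$, the points $\tau$ obtained with $m_2=0$ are already dense in $\mathfrak H$.

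(2) Take $\tau=(r+s\ii)/m$, where $r$ is an even integer and $s,m$ are odd positive integers. Such points are dense in $\mathfrak H$. Multiplication by $m\ii$ and multiplication by $m$ both send $\ZZ+\ZZ\tau$ into $\ZZ+\ZZ\frac\ii2$. Modulo this lattice, the first sends $(\frac12,\frac\tau2)$ to $(0,\frac12)$, and the second sends it to $(\frac12,0)$. These are the required $\psi_0$ and $\psi_1$.
\end{proof}

\section{Conic bundles of dimension four}\label{sec:conics}

This section concerns the linear section $z_2=z_3=0$ of the sixfold, over $k=\CC$. Section \ref{subsec:lower} exhibits three unramified classes and proves that they are non-zero for very general parameters. Rationality is no longer available to control the special fibres, so Section \ref{subsec:upper} proves directly that these classes generate the third unramified cohomology.

\subsection{Three unramified classes}\label{subsec:lower}

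\begin{num}\label{num:fourfold}
Let $f=f_\lambda$ and $g=f_\mu$, and keep the notation $D$, $K$, $c_\pm$ of Paragraphs \ref{num:setup} and \ref{num:kummer}. Consider the fourfold
\[
Y=Y_{\lambda,\mu}:\qquad z_0^2-x_1z_1^2=t^4-f(x_1)^2g(x_2)^2 .
\]
Its function field is that of the conic over $K$ with class
\[
Q=(x_1,c_+c_-).
\]
This conic splits over $K(\sqrt{x_1})$, so $Y$ is unirational.

For each root $e\in\{0,1,\mu\}$ of $g$, put
\[
\theta_e=(x_1,x_2-e,c_+)\in H^3(\CC(Y)).
\]
An affine change of $x_2$ taking $e$ to $0$ and another root to $1$, followed by a rescaling of $t,z_0,z_1$, identifies $(Y_{\lambda,\mu},\theta_e)$ with $(Y_{\lambda,\mu'},\theta_0)$. Here we may take $\mu'=1-\mu$ for $e=1$, and $\mu'=1-\mu^{-1}$ for $e=\mu$.
\end{num}

\begin{lm}\label{lm:three}
The classes $\theta_e$ are unramified and have sum zero. The class $\theta_e$ vanishes if there is an isogeny $\psi:E_\mu\to E_\lambda$ with $\psi(e,0)=0$ and $\psi(E_\mu[2])=\{0,(0,0)\}$.
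\end{lm}

\begin{proof}
The sum is $(x_1,g(x_2),c_+)$. It vanishes by \eqref{eq:tsen} and Lemma \ref{lm:dichotomy}, applied to the symbol $(x_1,g(x_2))$.

For the other assertions we may assume that $e=0$. Over $\CC(Y)$ we have $(x_1,c_+)=(x_1,c_-)$, so $\theta_0$ is unramified by Propositions \ref{prop:unramified} and \ref{prop:kummer}. The vanishing follows from Proposition \ref{prop:kummer} and Lemma \ref{lm:dichotomy}.
\end{proof}

\begin{num}\label{num:W}
If $g(e)\neq0$, rescaling $t,z_0,z_1$ identifies the fibre $x_2=e$ of $Y$ with the threefold
\[
W:\qquad y_0^2-x_1y_1^2=w^4-f(x_1)^2 .
\]
On this fibre the class $(x_1,c_+)$ specializes to $\gamma=(x_1,w^2-f(x_1))$.

The class $\gamma$ is non-zero in $H^2(\CC(W))$. Indeed, over $\CC(x_1,w)$ the two classes $(x_1,w^2\mp f(x_1))$ have residue $(x_1)$ along the curves $w^2=\pm f(x_1)$. This residue is non-zero, because $[P]-[O]$ is not principal. So both classes are non-zero, and by (H3) their sum generates the kernel of restriction to $\CC(W)$.
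\end{num}

The proof of the next proposition is Gabber's degeneration argument \cite[Appendix]{CT02}; compare \cite{BO,CT19}.

\begin{prop}\label{prop:nonzero}
If $\mu$ is transcendental over $\QQ(\lambda)$, then the three classes $\theta_e$ are non-zero.
\end{prop}

\begin{proof}
By Paragraph \ref{num:fourfold} it suffices to treat $\theta_0$. Let $k_0$ be the algebraic closure of $\QQ(\lambda)$ in $\CC$. An extension of algebraically closed ground fields is injective on the Galois cohomology of function fields. So if $\theta_0$ vanishes over $\CC$, it already vanishes over a finite extension of $k_0(\mu)$. It then vanishes over the ground field $k_0((\varepsilon))$, where $\mu=\varepsilon^{4m}$ for a suitable $m\geq1$.

Over this field substitute $x_2=\varepsilon^{2m}\xi$. Then
\[
g(x_2)=\rho^2u,\qquad \rho=\ii\varepsilon^{2m}\xi,\qquad u=(1-\varepsilon^{2m}\xi)(1-\varepsilon^{2m}\xi^{-1}).
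\]
With $t=\rho w$ and $z_j=\rho^2y_j$, the equation of $Y$ and the class become
\[
y_0^2-x_1y_1^2=w^4-u^2f(x_1)^2,\qquad \theta_0=\big(x_1,\xi,w^2-uf(x_1)\big).
\]
The equation defines a scheme over $k_0[[\varepsilon]]$ with integral special fibre $W_{k_0}\times\mathbf G_m$. At the generic point of this fibre, the three entries of $\theta_0$ are units, and $\theta_0$ specializes to $\gamma\cup(\xi)$. This class has residue $\gamma\neq0$ at $\xi=0$, a contradiction.
\end{proof}

\subsection{Generation of the third unramified cohomology}\label{subsec:upper}

\begin{num}
We use the following facts about cohomology with coefficients in $\QQ/\ZZ$, over a field $M\supset\CC$.
\begin{enumerate}
\item[(R1)] Let $C$ be a smooth projective conic over $M$. A class in $H^3(M(C),\QQ/\ZZ)$ that is unramified at all closed points of $C$ comes from $M$. This is due to Suslin; see \cite[Th.~5]{KRS}.
\item[(R2)] A class over $M(t)$ that is unramified at all closed points of $\AA^1_M$ comes from $M$.
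\item[(R3)] On a smooth projective curve over $M$, the corestrictions to $M$ of the residues of a class have sum zero.
\item[(R4)] On a surface over $M$, the residue maps from the generic point to the curves, and from the curves to the closed points, have composite zero.
\end{enumerate}
For the last three facts, see \cite[Prop.~2.2, Rem.~2.5 and Lem.~3.3]{Ros}.
\end{num}

\begin{lm}\label{lm:elliptic}
Let $\Omega\supset\CC$ be a field, let $\delta\in\Omega^\times$, and let $\mathcal E$ be the smooth projective curve $t^2=\delta f(x_1)$ over $\Omega$. Let $h\in\Omega(\mathcal E)^\times$. Suppose that $(x_1,h)$ is unramified at all closed points other than $(1,0)$, $(\lambda,0)$ and $O$. Then $(x_1,h)=(x_1,h_0)$ for some $h_0\in\Omega^\times$.
\end{lm}

\begin{proof}
At $(1,0)$ and $(\lambda,0)$, the function $x_1$ is a square in the completion, so the class is unramified there. Since $O$ is a rational point, (R3) shows that it is unramified at $O$ as well.

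Let $\pi:\widetilde{\mathcal E}\to\mathcal E$ be the \'etale double cover defined by $\sqrt{x_1}$. The curve $\widetilde{\mathcal E}$ is geometrically connected of genus $1$, and it has a rational point $R$ above $(1,0)$. At a closed point where $h$ has odd order, the residue of $(x_1,h)$ is the class of the fibre of $\pi$. Every such point therefore splits in $\widetilde{\mathcal E}$. As $\pi_*\pi^*=2$, it follows that $\dv(h)=\pi_*\Delta$ for some divisor $\Delta$ on $\widetilde{\mathcal E}$, necessarily of degree $0$.

By Riemann--Roch, $\Delta=[R']-[R]+\dv(h')$ for a rational point $R'$ and a function $h'$. The points $\pi(R')$ and $\pi(R)$ are linearly equivalent, hence equal. Thus $\dv(h)=\dv(\mathrm N h')$, where $\mathrm N$ is the norm of $\pi$. We conclude that $h=h_0\,\mathrm Nh'$ with $h_0\in\Omega^\times$, and $(x_1,\mathrm Nh')=0$.
\end{proof}

\begin{thm}\label{thm:generation}
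For all $\lambda,\mu\in\CC\setminus\{0,1\}$, the group $H^3_\nr(Y_{\lambda,\mu},\QQ/\ZZ)$ is generated by $\theta_0$ and $\theta_1$.
\end{thm}

\begin{proof}
By (R1), an unramified class is the image of some $\theta\in H^3(K,\QQ/\ZZ)$. We will determine the residues of $\theta$ on a suitable surface over $\Omega=\CC(x_2)$.

\smallskip
\emph{Step 1: the surface.} Put $r=t^2/x_1$, so that $K=\Omega(t,r)$, and let
\[
\Sigma=\Spec\Omega[t,r,r^{-1}].
\]
The functions $x_1=t^2/r$ and $G=g(x_2)(x_1-1)(x_1-\lambda)$ are regular on $\Sigma$. We have $c_\pm=x_1(r\mp G)$ and $(x_1)=(r)$, hence
\[
(x_1,c_\pm)=(r,r\mp G),\qquad Q=(r,r^2-G^2).
\]
Let $C_\pm\subset\Sigma$ be the closed subscheme $r=\pm G$. Eliminating $r$ identifies it with the complement of $(1,0)$, $(\lambda,0)$ and $O$ in the elliptic curve
\[
t^2=\pm g(x_2)f(x_1)
\]
over $\Omega$. In particular, $C_+$ and $C_-$ are smooth integral curves on which $r$ is not a square. They are disjoint because $r$ is a unit.

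\smallskip
\emph{Step 2: residues away from $C_\pm$.} The conic with function field $\CC(Y)$ has the model
\[
y_0^2-ry_1^2=(r^2-G^2)y_2^2
\]
over $\Sigma$. Let $\Gamma\subset\Sigma$ be an integral curve with function field $\kappa$. The fibre of the model over $\kappa$ is integral. Its generic point therefore defines a valuation of $\CC(Y)$ with ramification index $1$ over $\Gamma$. It follows that the Brauer class $\partial_\Gamma\theta$ vanishes over the function field of this fibre.

If $\Gamma\neq C_\pm$, the fibre is a smooth conic, and Witt's theorem gives $\partial_\Gamma\theta\in\{0,\bar Q\}$. As $\Sigma$ is factorial, we may choose a function $\varphi$ whose divisor is the sum of the finitely many $\Gamma\neq C_\pm$ with $\partial_\Gamma\theta\neq0$. Replace $\theta$ by $\theta-Q\cup(\varphi)$. This does not change its image over $\CC(Y)$, and the new class has no residues on $\Sigma$ outside $C_+$ and $C_-$.

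\smallskip
\emph{Step 3: residues along $C_\pm$.} For $\Gamma=C_\pm$, the function field of the fibre is purely transcendental over $\kappa(\sqrt r)=\kappa(\sqrt{x_1})$. So $\partial_{C_\pm}\theta$ is split by $\sqrt{x_1}$, and has the form $(x_1,h_\pm)$ with $h_\pm\in\kappa^\times$.

The curves $C_+$ and $C_-$ are smooth and disjoint, so (R4) shows that this class is unramified at every closed point of $C_\pm$. By Lemma \ref{lm:elliptic} we may take $h_\pm\in\Omega^\times$. Then
\[
\theta-(h_+,r,r-G)-(h_-,r,r+G)
\]
has no residue on $\Sigma$. By (R2) it comes from $H^3(\Omega(r),\QQ/\ZZ)$, which is zero by (H1). Since $(x_1,c_+)=(x_1,c_-)$ over $\CC(Y)$, the image of $\theta$ is
\[
(h,x_1,c_+),\qquad h=h_+h_-\in\CC(x_2)^\times .
\]

\emph{Step 4: residues along the fibres of $x_2$.} Let $e\in\CC$ with $g(e)\neq0$. By Paragraph \ref{num:W}, the residue of $(h,x_1,c_+)$ along the divisor $x_2=e$ of $Y$ is $\operatorname{ord}_e(h)\,\gamma$, and $\gamma\neq0$. Thus $h$ has even order at $e$. Up to a square, $h$ is therefore a product of some of $x_2$, $x_2-1$ and $x_2-\mu$. Our class lies in the span of the $\theta_e$, and $\theta_\mu=\theta_0+\theta_1$ by Lemma \ref{lm:three}.
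\end{proof}

\section{Applications}\label{sec:applications}

Section \ref{subsec:families} passes to smooth projective models and proves Theorems \ref{thmi:families} and \ref{thmi:fourfolds}. Section \ref{subsec:reduction} applies Theorem \ref{thmi:criterion} to the reductions of a single equation with integer coefficients.

\subsection{Smooth projective families}\label{subsec:families}

\begin{num}\label{num:models}
Let $U\to B_0$ be a smooth surjective morphism of smooth quasi-projective complex varieties, with irreducible fibres. Resolve the singularities of a relative projective compactification of $U$, without modifying $U$. Generic smoothness then gives a non-empty Zariski open subset $B\subset B_0$ and a smooth projective family over $B$, with connected fibres, whose fibre at every $b\in B$ contains $U_b$ as a dense open subset.

We have no control over the closed set $B_0\setminus B$. This causes no difficulty, because the special parameters in Lemma \ref{lm:density} are dense.
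\end{num}

\begin{thm}\label{thm:families}
Let $n\geq3$. There are a non-empty Zariski open subset $B\subset(\CC\setminus\{0,1\})^2$ and a smooth projective family $\mathcal X\to B$ of unirational varieties of dimension $2^n-2$ such that, for every $b=(\lambda,\mu)\in B$, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\mathcal X_b$ is rational;
\item[(ii)] $\mathcal X_b$ is retract rational;
\item[(iii)] $H^n_\nr(\mathcal X_b,\ZZ/2)=0$;
\item[(iv)] $(\lambda,\mu)$ is linked.
\end{enumerate}
They hold exactly on a dense countable union of curves in $B$. For $n=3$, they are also equivalent to $Z^4(\mathcal X_b)=0$.
\end{thm}

\begin{proof}
Take $f=f_\lambda$ and $g=f_\mu$. In the affine space with coordinates $\lambda,\mu,x_1,x_2,t,s_3,\dots,s_{n-1}$, consider the open subset
\[
\lambda(\lambda-1)\mu(\mu-1)\,x_1x_2\,(t^4-D^2)\prod_{j=3}^{n-1}(s_j^4-1)\neq0 .
\]
Over it, the quadrics of Paragraph \ref{num:tower} are smooth with geometrically irreducible fibres. Let $U$ be their fibre product. It is smooth over $(\CC\setminus\{0,1\})^2$, and its fibre at $(\lambda,\mu)$ is a variety whose function field is the corresponding $K_n$.

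Paragraph \ref{num:models} provides the family. The equivalences follow from Theorem \ref{thm:explicit} and (H2), and the description of the locus follows from Lemma \ref{lm:density}(1).

Finally let $n=3$. The birational invariant $Z^4$ vanishes on rational varieties. If $(\lambda,\mu)$ is not linked, then $H^3_\nr(\mathcal X_b,\QQ/\ZZ)$ contains the non-zero group $H^3_\nr(\mathcal X_b,\ZZ/2)$, so $Z^4(\mathcal X_b)\neq0$ by (H4).
\end{proof}

\begin{thm}\label{thm:fourfolds}
There are a non-empty Zariski open subset $B\subset\CC\setminus\{0,1\}$ and a smooth projective family $\mathcal Y\to B$ of unirational fourfolds such that $Z^4(\mathcal Y_\mu)\simeq(\ZZ/2)^2$ for every transcendental $\mu\in B$, while $Z^4(\mathcal Y_\mu)=0$ for a dense set of $\mu\in B$.
\end{thm}

\begin{proof}
Let $\lambda_0=\ell(\ii/2)$. It is an algebraic number, since $E_{\lambda_0}$ has complex multiplication. Apply Paragraph \ref{num:models} to the family of open subsets $x_1(t^4-D^2)\neq0$ of the fourfolds $Y_{\lambda_0,\mu}$. By (H4) and Theorem \ref{thm:generation}, the group $Z^4(\mathcal Y_\mu)$ is isomorphic to the group generated by $\theta_0$ and $\theta_1$.

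If $\mu$ is transcendental, then $\theta_0$, $\theta_1$ and $\theta_0+\theta_1=\theta_\mu$ are non-zero by Proposition \ref{prop:nonzero}. If $\mu$ lies in the dense set of Lemma \ref{lm:density}(2), then $\theta_0=\theta_1=0$ by Lemma \ref{lm:three}.
\end{proof}

\begin{rem}
Unramified cohomology is a stable birational invariant. Taking products with projective spaces therefore extends Theorem \ref{thm:families} to every dimension at least $2^n-2$, and Theorem \ref{thm:fourfolds} to every dimension at least $4$.
\end{rem}

\subsection{Reduction modulo primes}\label{subsec:reduction}

The set of primes at which a variety acquires geometrically rational reduction is studied in \cite{FHV}. In the following example this set can be determined exactly, apart from the primes $2$ and $3$.

\begin{prop}\label{prop:reduction}
The hypersurface
\[
z_0^2-x_1z_1^2-x_2z_2^2+x_1x_2z_3^2=t^4-(x_1^3-x_1)^2(x_2^3+3x_2^2+3x_2)^2
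\]
is not retract rational over $\CC$. Let $p\geq5$ be prime. Over $\overline{\FF}_p$, the hypersurface is rational if $p\equiv11\pmod{12}$, and is not retract rational otherwise.
\end{prop}

\begin{proof}
We apply Theorem \ref{thm:explicit} with $n=3$. The curves $E:y^2=x^3-x$ and $E':y^2=(x+1)^3-1$ have complex multiplication by $\QQ(\sqrt{-1})$ and $\QQ(\sqrt{-3})$. They are therefore not isogenous over $\CC$.

In characteristic $p\geq5$, the curve $E$ is supersingular exactly when $p\equiv3\pmod4$, and $E'$ exactly when $p\equiv2\pmod3$. If both are ordinary, their endomorphism algebras are the two fields above. If only one is ordinary, their endomorphism algebras again differ. So unless $p\equiv11\pmod{12}$, the curves are not isogenous and the cubics are not linked.

If $p\equiv11\pmod{12}$, both curves are supersingular, and $\Hom(E',E)$ is free of rank $4$. A homomorphism killing $E'[2]$ is divisible by $2$, so the map
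\[
\Hom(E',E)/2\longrightarrow\Hom(E'[2],E[2])
\]
is injective. Both groups have $16$ elements, so it is bijective, and the cubics are linked.
\end{proof}

\end{document}
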